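\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\euler}{\mathrm{e}}
\newcommand{\Eins}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Percolation preserves Sobolev inequalities and\\ Gaussian bounds on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
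\maketitle

\begin{abstract}
We show that Gaussian heat kernel bounds survive the random deletion of edges. Consider any graph of bounded degree with Gaussian upper bounds, volume doubling and volume growth of exponent larger than two. If each edge is deleted with a small probability, then the infinite clusters satisfy Sobolev inequalities and the same upper bounds on large scales. No symmetry, isoperimetric inequality or Poincar\'e inequality is required. If a Poincar\'e inequality holds, then lower bounds are inherited as well. On graphs of polynomial growth, the decay $t^{-n/2}$ of the heat kernel passes to the clusters for every $n>2$, and the threshold two cannot be lowered. These results follow from a comparison of the Green operators before and after percolation.
\\
\textbf{Keywords}: graph, heat kernel, Sobolev, Gaussian bound, percolation
\\
\textbf{2020 MSC}: 60K35, 60K37, 35K08, 39A12
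\end{abstract}

\tableofcontents

\section{Introduction and main results}

Since the work of Varopoulos \cite{Var85} and Grigor'yan \cite{Gri94}, heat kernel upper bounds are known to be equivalent to Sobolev and Faber-Krahn inequalities. For graphs, the localized form of this equivalence is due to Coulhon and Grigor'yan \cite{CG98}, and two-sided bounds were characterized by Delmotte \cite{Del99}. A main use of such theorems is stability: the bounds persist when the edge weights are changed by bounded factors.

On irregular graphs, the functional inequalities can be expected only in large balls. Barlow and Chen \cite{BC16}, Keller and Rose \cite{KR24}, and Rose \cite{Ros24,Ros26} developed the theory in this form. The model example is a supercritical percolation cluster of $\ZZ^d$. Its transience for $d\geq3$ was shown in \cite{GKZ93}, its heat kernel decay in \cite{MR04}, and its Gaussian bounds by Barlow \cite{Bar04}, see also \cite{Sap17}. This raises the stability question which belongs to the large-scale theory. \emph{If a graph satisfies Sobolev inequalities, do its percolation clusters satisfy them on large scales?} Deleting edges is not a bounded perturbation, so the characterizations alone give no answer.

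The study of potential theory under percolation on general graphs was initiated in \cite{BLS99}. The heat kernel results known to us rest on the geometry of lattices or groups, or on isoperimetric inequalities, which pass to the clusters in anchored form \cite{CP04,Pet08,Hut23}. Isoperimetry cannot answer the question. A Sobolev inequality of dimension $n$ yields only an isoperimetric inequality of dimension $n/2$, cf.~\cite{CL94}, and this leads to the decay $t^{-n/4}$ instead of $t^{-n/2}$. Even the existence of infinite clusters under a Sobolev inequality is recent. It was proved for $n>4$ in \cite{DGRSY20} and for $n>2$ by Easo, Severo and Tassion \cite{EST25}.
\\

Here we answer the question affirmatively for a small deletion probability, on all graphs of bounded degree and polynomial growth whose Sobolev dimension exceeds two. The main obstacle is that a deleted edge need not admit a short detour, or any detour. Such edges may even be needed, collectively, for the Sobolev inequality. We use three ideas to deal with them.

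The first is to give the deleted edges a small conductance $s$ and to test the Green operator only with functions that are smooth on a scale polynomial in $1/s$. The Sobolev inequality then makes the influence of each edge so small that the resulting random matrix concentrates.

The second is a bound on the mean of this matrix which does not deteriorate as $s\to0$. We obtain it by resampling a ball around each deleted edge.

The third is an induction on scales for a very crude coercivity constant. The crude estimate on small sets gives the sharp bound on the mean, and the sharp bound gives the crude estimate on much larger sets.

\subsection{Set-up}

Let $X$ be an infinite connected graph with edge set $E$, standard weights, counting measure and vertex degrees at most $D$. We write $d$ for the combinatorial distance, $B_x(r)$ for closed balls and $V_x(r)=|B_x(r)|$. An edge \emph{touches} a set if it has an endpoint in it. The functions supported in $U\subset X$ are denoted by $\cC(U)$ and those of finite support by $\cC_c(X)$. For an edge $e=\{x,y\}$ with an arbitrary fixed orientation let $\nabla_ef=f(x)-f(y)$, and set
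\[
\cE(f)=\sum_{e\in E}(\nabla_ef)^2,\qquad \Delta f(x)=\sum_{y\sim x}(f(x)-f(y)).
\]
The heat kernel $p_t$ is the kernel of $\euler^{-t\Delta}$.

\begin{definition}
The following conditions are understood with constants independent of $x,y\in X$ and $r\geq1$.
\begin{itemize}
\item[(S)] \emph{Sobolev inequality}: for some $\nu>2$ and all $f\in\cC(B_x(r))$,
\[
\frac{V_x(r)^{2/\nu}}{Cr^2}\|f\|_{\frac{2\nu}{\nu-2}}^2\leq \cE(f)+\frac1{r^2}\|f\|_2^2 .
\]
\item[(G)] \emph{Gaussian upper bound}: $p_t(x,y)\leq CV_x(\sqrt t)^{-1}\euler^{-cd(x,y)^2/t}$ for $t\geq1\vee d(x,y)$.
\item[(V)] \emph{Volume doubling}: $V_x(2r)\leq CV_x(r)$.
\item[(P)] \emph{Poincar\'e inequality}: for all $f$,
\[
\min_{a\in\mathbb R}\sum_{B_x(r)}(f-a)^2\leq Cr^2\sum_{e\subset B_x(2r)}(\nabla_ef)^2.
\]
\item[(S$_n$)] \emph{Uniform Sobolev inequality}, $n>2$: $\|f\|^2_{\frac{2n}{n-2}}\leq C\cE(f)$ for all $f\in\cC_c(X)$.
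\item[(V$_N$)] \emph{Polynomial growth}, $N\geq1$: $V_x(r)\leq Cr^N$.
\end{itemize}
\end{definition}

Condition (S) is equivalent to the conjunction of (G) and (V), see \cite{CG98,KR24}. Condition (S$_n$) is equivalent to $p_t(x,x)\leq Ct^{-n/2}$ for all $x$ and $t>0$, see \cite{Var85}.

Declare each edge \emph{closed} with probability $\eps$, independently, and \emph{open} otherwise. Let $\omega$ be the set of open edges. The components of $(X,\omega)$ are the \emph{clusters}, and $X_\infty$ is the union of the infinite ones. The energy and heat kernel of $(X,\omega)$ are $\cE_\omega$ and $p^\omega_t$. Distances and balls always refer to the original graph.

Let $U\subset X$ be finite. An \emph{island} of $U$ is a cluster contained in $U$, and $I(U)$ is the union of these islands. Let $\Delta_U$ be the Dirichlet Laplacian on $\cC(U)$ and $G_U=\Delta_U^{-1}$. The Dirichlet Laplacian of $(X,\omega)$ is invertible on $\cC(U\setminus I(U))$. Its inverse $G^\omega_U$, extended by zero on $\cC(I(U))$, satisfies
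\begin{equation}\label{eq:var}
\langle\mu,G_U^\omega\mu\rangle=\sup_{f\in\cC(U),\ \cE_\omega(f)\leq1}\langle\mu,f\rangle^2,\qquad \mu\in\cC(U\setminus I(U)).
\end{equation}

\begin{notation}
The constants $C,c>0$ may change from line to line. Unless stated otherwise they depend only on the graph and on the constants in the hypotheses, and never on $\eps$ or $U$.
\end{notation}

\subsection{Main results}

We begin with graphs which satisfy Gaussian bounds.

\begin{theorem}[Gaussian bounds]\label{thm:gauss}
Assume {\rm(S)}, and $V_x(r)\geq cr^n$ for some $n>2$ and all $x\in X$, $r\geq1$. There are $\eps_0>0$ and $\nu'>2$ with the following property. For $\eps\leq\eps_0$ and $a\in(0,1)$ there are random variables $T_x$ with $\PP(T_x>t)\leq C_a\exp(-t^{c_a})$ such that almost surely $X_\infty\neq\emptyset$ and the following holds for all $x\in X_\infty$.
\begin{enumerate}[(i)]
\item For $t\geq T_x$ and $d(x,y)\leq t$,
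\[
p^\omega_t(x,y)\leq\frac{C}{V_x(\sqrt t)}\,\euler^{-cd(x,y)^2/t}\qquad\text{and}\qquad p^\omega_t(x,x)\geq\frac{c}{V_x(\sqrt t)}.
\]
\item For $r\geq T_x$ we have $|B_x(r)\cap X_\infty|\geq V_x(r)/2$ and
\[
\frac{V_x(r)^{2/\nu'}}{Cr^2}\|f\|^2_{\frac{2\nu'}{\nu'-2}}\leq\cE_\omega(f),\qquad f\in\cC(B_x(r)\cap X_\infty).
\]
\item If $X$ also satisfies {\rm(P)}, then for $t\geq T_x$ and $y\in X_\infty$ with $d(x,y)\leq t^{1-a}$,
\[
p^\omega_t(x,y)\geq\frac{c}{V_x(\sqrt t)}\,\euler^{-Cd(x,y)^2/t}.
\]
\end{enumerate}
\end{theorem}

Next, we drop volume doubling and consider uniform bounds.

\begin{theorem}[Uniform bounds]\label{thm:uniform}
Assume {\rm(S$_n$)} and {\rm(V$_N$)}. There is $\eps_0>0$ such that for $\eps\leq\eps_0$ there are random variables $T_x$ with $\PP(T_x>t)\leq C\exp(-t^c)$ and, almost surely,
\[
p_t^\omega(x,y)\leq Ct^{-n/2}\euler^{-cd(x,y)^2/t},\qquad x\in X_\infty,\quad t\geq T_x\vee d(x,y).
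\]
In particular, every infinite cluster is transient.
\end{theorem}

\begin{remark}[The threshold two]
For every $n<2$ there are Vicsek trees of bounded degree and polynomial growth with $p_t(x,x)\leq Ct^{-n/2}$, see \cite{BCG01}. On a tree of polynomial growth all clusters are finite for every $\eps>0$. Hence, the threshold two for the decay exponent cannot be lowered.
\end{remark}

\begin{remark}[Scope]
Theorem~\ref{thm:gauss} applies to all graphs of bounded degree which are roughly isometric to a nilpotent group of growth at least cubic. Parts (i) and (ii) also cover graphs without (P), such as connected sums of lattices. Theorem~\ref{thm:uniform} covers, for instance, graphical Sierpinski carpets of spectral dimension larger than two. On $\ZZ^d$, the result of \cite{Bar04} is stronger than ours: it includes $d=2$, the whole supercritical phase, and lower bounds up to $d(x,y)\leq t$. We make no claim for large $\eps$ or for superpolynomial growth.
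\end{remark}

Both theorems rest on the following comparison, which holds in every finite set.

\begin{theorem}[Green operators]\label{thm:green}
Assume {\rm(S$_n$)} and {\rm(V$_N$)}. There is $\theta>0$, and for every $\delta\in(0,1]$ there are $\eps_0,K_0>0$, such that the following holds. Let $\eps\leq\eps_0$, $K\geq K_0$ and $|U|\leq\exp(K^\theta)$. Then, with probability at least $1-\exp(-K^\theta)$,
\begin{equation}\label{eq:green}
\langle\mu,G_U\mu\rangle\leq\langle\mu,G_U^\omega\mu\rangle\leq(1+\delta)\langle\mu,G_U\mu\rangle+K\|\mu\|_2^2\quad\text{for all }\mu\in\cC(U\setminus I(U)).
\end{equation}
\end{theorem}

\begin{remark}[The additive error]
We may take $K$ to be a power of $\log|U|$. This cannot be avoided, since in a box $U\subset\ZZ^d$ the cluster contains dangling paths of length comparable to $\log|U|$.
\end{remark}

\subsection{Strategy of the proofs}

In Section~\ref{sec:conc} we prove the concentration estimate, Proposition~\ref{prop:conc}. It uses the matrix Efron-Stein inequality of \cite{PMT16}. We also record a consequence of the cutset bound of \cite{EST25}.

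In Section~\ref{sec:mean} we introduce the coercivity constant $\kappa(U)$ and bound the mean, Proposition~\ref{prop:mean}. Resampling arguments are familiar from stochastic homogenization \cite{GO11}. Summing resistances over level sets goes back to \cite{BK05}.

Section~\ref{sec:ind} contains the induction, Proposition~\ref{prop:step}. As in the multiscale analysis of \cite{DK89}, it tolerates a limited number of bad pieces. The localization uses the sparse covers of \cite{AP90}.

In Section~\ref{sec:fk} we pass from Faber-Krahn inequalities around one vertex to heat kernel bounds, by a variant of the weighted estimates of Nash, Davies and Grigor'yan, cf.~\cite{Gri94,Bar17}. The main theorems are proved in Section~\ref{sec:proofs}. The lower bound is obtained there by perturbation, using that $\delta$ in \eqref{eq:green} is small.

\section{Sobolev implies small islands and concentration}\label{sec:conc}

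In Sections~\ref{sec:conc}--\ref{sec:ind} we assume (S$_n$) and (V$_N$), and we set
\[
q=\frac{2n}{n-2},\qquad\alpha=\frac2q\in(0,1).
\]
If $f\in\cC_c(X)$ satisfies $|f|\geq t$ on a set $S$, then (S$_n$) gives
\begin{equation}\label{eq:cap}
t^2|S|^\alpha\leq C\cE(f).
\end{equation}

\begin{lemma}[Islands]\label{lem:islands}
There is $\eps_1>0$ such that for $\eps\leq\eps_1$, $x\in X$ and $k\geq1$, the following event has probability at most $C\min\{\eps,\exp(-ck^\alpha)\}$: the vertex $x$ lies in a finite connected set $W$ with $|W|\geq k$ whose boundary edges are all closed.
\end{lemma}

\begin{proof}
By \eqref{eq:cap}, the capacities of single vertices are bounded below, that is, $X$ is uniformly transient. For such graphs it is proved in \cite{EST25} that there is $C_0$ such that, for all $x$ and $m$, at most $C_0^m$ minimal edge cutsets of size $m$ separate $x$ from infinity.

The edges from $W$ to the infinite components of $X\setminus W$ form such a cutset. By \eqref{eq:cap}, applied to the indicator of the enclosed set, its size is at least $1\vee ck^\alpha$. Now sum $(C_0\eps)^m$ over these sizes.
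\end{proof}

From now on $\eps\leq\eps_1$. For $s\in(0,1]$, give conductance $1$ to open edges and conductance $s$ to closed edges. The resulting energy $\cE_s$ satisfies
\[
s\cE\leq\cE_s\leq\cE_\omega+s\cE .
\]
Fix a finite set $U$. Let $\Delta_s$ be the operator of $\cE_s$ on $\cC(U)$, and let $G_s=\Delta_s^{-1}$, with symmetric kernel $G_s(x,y)$.

\begin{lemma}[Green function]\label{lem:g}
Let $x\in U$ and $g=G_s(x,\cdot)$.
\begin{enumerate}[(a)]
\item We have $0\leq g\leq g(x)\leq C/s$ and $\cE(g)\leq C/s^2$. The non-empty sets of the form $\{g>t\}$, $t\geq0$, or $\{g\geq t\}$, $t>0$, are connected in $X$ and contain $x$.
\item For $0\leq t'<t$, the function $f=(g\wedge t-t')_+$ satisfies $\cE_s(f)\leq t-t'$.
\item We have $|\nabla_eg|\leq1$ for every open edge $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the maximum principle and $g(x)^2\leq C\cE(g)\leq C\cE_s(g)/s=Cg(x)/s$. In (b) we have $(\nabla_ef)^2\leq\nabla_ef\,\nabla_eg$, so $\cE_s(f)\leq\cE_s(f,g)=f(x)\leq t-t'$. For (c), apply (b) to the values of $g$ at the endpoints of $e$.
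\end{proof}

We now smooth with the heat semigroup of the original graph. Set
\[
T=s^{-11q},\qquad P=\euler^{-T\Delta_U},\qquad M_s=\Delta_U^{1/2}PG_sP\Delta_U^{1/2}.
\]
For $f\in\cC(U)$, the spectral theorem gives
\begin{equation}\label{eq:P}
\cE(Pf)\leq\cE(f),\qquad\cE(Pf)\leq T^{-1}\|f\|_2^2,\qquad\|f-Pf\|_2^2\leq T\cE(f).
\end{equation}
Writing $\Delta_U^{1/2}Pf=(\Delta_U^{1/2}PG_s^{1/2})\Delta_s^{1/2}f$, we also get
\begin{equation}\label{eq:M}
\cE(Pf)\leq\|M_s\|\big(\cE_\omega(f)+s\cE(f)\big).
\end{equation}

\begin{proposition}[Concentration]\label{prop:conc}
There is $s_0>0$ such that for $s\leq s_0$ and all finite $U$,
\[
\PP\big(\|M_s-\EE M_s\|>s\big)\leq|U|\,\euler^{-1/s}.
\]
\end{proposition}

\begin{proof}
Let $M_s^{e}$ be the matrix obtained by resampling the edge $e$, and let $\EE'$ denote the expectation over the resampling. Put $\Sigma=\frac12\sum_e\EE'(M_s-M_s^e)^2$. The matrix Efron-Stein inequality \cite[Theorem~4.2]{PMT16} states that
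\begin{equation}\label{eq:ES}
\EE\tr(M_s-\EE M_s)^{2k}\leq\big(2(2k-1)\big)^k\,\EE\tr\Sigma^k,\qquad k\in\NN.
\end{equation}

For $e=\{x,y\}$ let $v_e=(\Eins_x-\Eins_y)\Eins_U$ and $w_e=\Delta_U^{1/2}PG_sv_e$. Changing the state of $e$ changes $\Delta_s$ by $\pm(1-s)v_ev_e^{\top}$. If $e$ is open, then $\langle v_e,G_sv_e\rangle\leq1$. Hence, the formula for the inverse of a rank one perturbation shows that $M_s-M_s^e=b_ew_ew_e^\top$ with $|b_e|\leq1/s$. Moreover, $\sum_ev_ev_e^\top=\Delta_U$ and $G_s\Delta_UG_s\leq s^{-1}G_s\leq s^{-2}G_U$. So $\sum_ew_ew_e^\top\leq s^{-2}$, and therefore
\[
\Sigma\leq s^{-4}\max_e\|w_e\|_2^2\leq4s^{-4}\max_{x\in U}\cE\big(PG_s(x,\cdot)\big).
\]

Let $g=G_s(x,\cdot)$ and $t=s^{10}$. By Lemma~\ref{lem:g} and (S$_n$),
\[
\cE(g\wedge t)\leq t/s=s^9,\qquad\|(g-t)_+\|_2^2\leq t^{2-q}\|g\|_q^q\leq Cs^{20-11q}.
\]
The first two bounds in \eqref{eq:P} give $\cE(Pg)\leq Cs^9$, so $\Sigma\leq Cs^5$. By \eqref{eq:ES} and Markov's inequality, the probability in question is at most $|U|(Cks^3)^k$. Take $k=\lceil1/s\rceil$.
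\end{proof}

\section{Coercivity on small balls implies averaged Green bounds}\label{sec:mean}

Let $\cN(U)$ be the span of the indicator functions of the islands of $U$. This is the kernel of $\cE_\omega$ on $\cC(U)$, and $\cN(U')\subset\cN(U)$ for $U'\subset U$.

\begin{definition}
For $f\in\cC(U)$ let $[f]=\min_{z\in\cN(U)}\cE(f-z)^{1/2}$. The \emph{coercivity constant} $\kappa(U)$ is the least $\kappa\geq1$ such that $[f]^2\leq\kappa\,\cE_\omega(f)$ for all $f\in\cC(U)$.
\end{definition}

Both $\kappa(U)$ and $I(U)$ depend only on the edges touching $U$. We fix the exponents
\[
\beta=\frac1{12q}=\frac\alpha{24},\qquad\eta=\frac\beta3,\qquad A=2q(N+2)+1,\qquad\gamma=\frac{\eta\beta}{2A}.
\]
For a given $\eps$, the induction concerns the following statement.
\begin{itemize}
\item[$H(R)$:] $\PP(\kappa(U)>r^\eta)\leq\exp(-r^\gamma)$ for all $r\in[1,R]$ and all $U$ contained in a ball of radius $r$.
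\end{itemize}
Call a ball $B$ of radius $\rho$ \emph{regular} if $\kappa(B)\leq\rho^\eta$ and every component of $I(B)$, taken in the graph $X$, has fewer than $\rho^\eta$ vertices. The boundary edges of such a component are closed. Under $H(\rho)$, Lemma~\ref{lem:islands} therefore shows that $B$ is irregular with probability at most
\[
\pi(\rho)=\exp(-\rho^\gamma)+C\rho^N\exp(-c\rho^{\eta\alpha}).
\]

The next lemma bounds the Green function independently of $s$. A number is called dyadic if it is of the form $2^i$, $i\geq0$.

\begin{lemma}[Resistance bound]\label{lem:res}
Let $o\in X$ and let $\rho$ be dyadic. Assume that $B_o(\rho')$ is regular for all dyadic $\rho'$ with $\rho<\rho'\leq4s^{-1/\alpha}$. Let $U$ be finite and $x\in U\cap B_o(\rho+1)$. Then either $x$ lies in an island of $U$ with fewer than $2\rho$ vertices, or $G_s(x,x)\leq C\rho$.
\end{lemma}

\begin{proof}
Suppose the first alternative fails. Let $g=G_s(x,\cdot)$ and $k_i=2^{i+1}\rho$ for $i\geq0$. Let $t_i\geq0$ be the $k_i$-th largest value of $g$ on $X$, counted with multiplicity. Let $J$ be the first index with $k_J\geq s^{-1/\alpha}$.

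The cluster of $x$ has at least $k_0$ vertices, or it has fewer and meets $X\setminus U$. In both cases Lemma~\ref{lem:g}(c) gives $g(x)\leq t_0+k_0$. At the other end, \eqref{eq:cap} and Lemma~\ref{lem:g}(b) give $t_J^2k_J^\alpha\leq C\cE(g\wedge t_J)\leq Ct_J/s$, so $t_J\leq C$.

Now let $i<J$ with $t_i>t_{i+1}$. The set $\{g>t_{i+1}\}$ is connected, contains $x$ and has fewer than $2k_i$ elements. Hence it lies in the regular ball $B=B_o(4k_i)$. The function $f=(g\wedge t_i-t_{i+1})_+$ belongs to $\cC(B)$ and has $\cE_\omega(f)\leq t_i-t_{i+1}$. So there is $z\in\cN(B)$ with
\[
\cE(f-z)\leq(4k_i)^\eta(t_i-t_{i+1}).
\]
The set $S=\{g\geq t_i\}$ is connected and $|S|\geq k_i\geq(4k_i)^\eta$. Thus $S\not\subset I(B)$, and each component of $S\cap I(B)$ is adjacent to a vertex of $S\setminus I(B)$. It follows that
\[
|S\setminus I(B)|\geq\frac{|S|}{1+D(4k_i)^\eta}\geq ck_i^{1-\eta}.
\]
On $S\setminus I(B)$ we have $f-z=t_i-t_{i+1}$. By \eqref{eq:cap},
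\[
t_i-t_{i+1}\leq Ck_i^{\eta-\alpha(1-\eta)}\leq Ck_i^{-\alpha/2}.
\]
Summing over $i$ gives $g(x)\leq k_0+C$.
\end{proof}

\begin{proposition}[Averaged Green bound]\label{prop:mean}
For every $\delta\in(0,1]$ there is $\eps_2(\delta)\in(0,\eps_1]$ with the following property. If $\eps\leq\eps_2(\delta)$, $s\in(0,1]$ and $H(4s^{-1/\alpha})$ holds, then $\EE M_s\leq1+\delta$ for all finite $U$.
\end{proposition}

\begin{proof}
Let $w\in\cC(U)$ with $\|w\|_2=1$, and put $\mu=P\Delta_U^{1/2}w$ and $u=G_s\mu$. Then
\begin{equation}\label{eq:mu}
\langle w,M_sw\rangle=\langle\mu,u\rangle=\cE_s(u),\qquad\langle\mu,G_U\mu\rangle\leq1,\qquad\|\mu\|_2^2\leq T^{-1}\leq s^2.
\end{equation}
We show that, on average, the closed edges carry a small part of $\cE(u)$.

For each edge $e$ choose an endpoint $o_e$. Let $\rho(e)$ be the largest dyadic $\rho\in[2,4s^{-1/\alpha}]$ for which $B_{o_e}(\rho)$ is irregular, and let $\rho(e)=1$ if there is none. Fix $e$ and a dyadic $\rho\leq4s^{-1/\alpha}$. Let $F$ and $F^+$ be the sets of edges touching $B_{o_e}(\rho)$ and $B_{o_e}(4\rho)$, respectively. Let $\omega'$ arise from $\omega$ by resampling all edges in $F$, and let $\Delta_s'$ and $u'$ be the corresponding operator and solution.

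\emph{Step 1.} We claim that on the event $\rho(e)=\rho$,
\begin{equation}\label{eq:surgery}
(\nabla_eu)^2\leq C\rho^{N+2}\Big(\sum_{e'\in F^+}(\nabla_{e'}u')^2+s^{-2}\sum_{B_{o_e}(4\rho)}\mu^2\Big).
\end{equation}
We have $u-u'=G_s\sigma$, where
\[
\sigma=\mu-\Delta_su'=(\Delta'_s-\Delta_s)u'.
\]
The second expression shows that $\sigma$ is supported in $U\cap B_{o_e}(\rho+1)$ and that $\|\sigma\|_1\leq2\sum_{e'\in F}|\nabla_{e'}u'|$.

Let $\mathcal I$ be the family of islands of $U$ in $\omega$ which meet $B_{o_e}(\rho+1)$ and have fewer than $2\rho$ vertices. They lie in $B_{o_e}(4\rho)$. For $W\in\mathcal I$, all edges of the boundary $\partial W$ have conductance $s$ in $\omega$. So the first expression for $\sigma$ gives
\[
\Big|\sum_W\sigma\Big|\leq\sum_W|\mu|+s\sum_{e'\in\partial W}|\nabla_{e'}u'|.
\]

Let $y\in U$. If $x$ is in the support of $\sigma$ and in no $W\in\mathcal I$, then $G_s(y,x)\leq G_s(x,x)\leq C\rho$ by Lemma~\ref{lem:res}. On each $W\in\mathcal I$, the function $G_s(y,\cdot)$ is bounded by $C/s$ and oscillates by at most $2\rho$, by Lemma~\ref{lem:g}. Hence
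\[
|u(y)-u'(y)|\leq C\rho\|\sigma\|_1+\frac Cs\sum_{W\in\mathcal I}\Big|\sum_W\sigma\Big|
\leq C\rho\sum_{e'\in F^+}|\nabla_{e'}u'|+\frac Cs\sum_{B_{o_e}(4\rho)}|\mu|.
\]
Since $|\nabla_eu|\leq|\nabla_eu'|+2\|u-u'\|_\infty$, the Cauchy-Schwarz inequality and (V$_N$) yield \eqref{eq:surgery}.

\emph{Step 2.} Let $\Omega_{e,\rho}$ be the event that $e$ is closed and, if $\rho\geq2$, that $B_{o_e}(\rho)$ is irregular. It contains the event that $e$ is closed and $\rho(e)=\rho$. It depends only on the states in $\omega$ of the edges in $F$, so it is independent of $\omega'$. Its probability is at most $\eps$, and at most $\pi(\rho)$ if $\rho\geq2$.

Multiply the right-hand side of \eqref{eq:surgery} by the indicator of $\Omega_{e,\rho}$, take expectations, and sum over $e$ and $\rho$. Note that $u'$ has the same law as $u$. For fixed $\rho$, each edge and each vertex occurs at most $C\rho^N$ times. With $Z=\EE\,\cE(u)<\infty$ and \eqref{eq:mu}, we obtain
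\[
\EE\sum_{e\text{ closed}}(\nabla_eu)^2\leq\zeta\,(Z+1),\qquad
\zeta=C\Big(\eps+\sum_{\rho\geq2\text{ dyadic}}\rho^{2N+2}\min\{\eps,\pi(\rho)\}\Big).
\]
The number $\zeta$ does not depend on $s$ or $U$, and $\zeta\to0$ as $\eps\to0$.

\emph{Step 3.} By \eqref{eq:mu}, $\cE_s(u)=\langle\mu,u\rangle\leq\cE(u)^{1/2}$. Thus $Z\leq Z^{1/2}+\zeta(Z+1)$. For $\zeta<1$ this implies $Z^{1/2}\leq(1+\zeta)/(1-\zeta)$. As $\EE\langle w,M_sw\rangle\leq Z^{1/2}$, the claim follows.
\end{proof}

\section{Green bounds imply coercivity on large sets}\label{sec:ind}

The following lemma allows us to work with functions of small supremum norm. It will make the bad pieces harmless.

\begin{lemma}[Bounded representatives]\label{lem:rep}
Let $k\in\NN$, $f\in\cC(U)$ and $b=\cE_\omega(f)^{1/2}$. There is $f_1\in\cC(U)$ with $\cE_\omega(f_1)\leq b^2$ and
\[
[f]\leq[f_1]+Ckb,\qquad\cE(f_1)^{1/2}\leq[f]+Ckb,\qquad\|f_1\|_\infty\leq k^{1/2}b+Ck^{-\alpha/2}[f].
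\]
\end{lemma}

\begin{proof}
After subtracting an element of $\cN(U)$, we may assume $\cE(f)=[f]^2$. Call an island small if it has fewer than $k$ vertices. On a set of at most $k$ vertices which is connected by open edges, $f$ oscillates by at most $k^{1/2}b$.

If $x$ is in no small island, then it lies in such a set which either meets $X\setminus U$ or has exactly $k$ vertices. In the second case, \eqref{eq:cap} shows that the set contains a vertex with $|f|\leq Ck^{-\alpha/2}[f]$. In both cases,
\[
|f(x)|\leq m:=k^{1/2}b+Ck^{-\alpha/2}[f].
\]

On each small island let $w$ be $f$ minus its mean over that island, and let $w=0$ elsewhere. Then $\|w\|_2\leq kb$, so $\cE(w)^{1/2}\leq Ckb$. Let $f_1$ be the truncation of $f-w$ to $[-m,m]$. The truncation only changes the constant values on small islands, so $f-w-f_1\in\cN(U)$. It also does not increase $\cE$. All assertions follow.
\end{proof}

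\begin{proposition}[Induction step]\label{prop:step}
There is $r_1$ with the following property. If $\eps\leq\eps_2(1)$, $r\geq r_1$ and $H(r)$ holds, then
\[
\PP\big(\kappa(U)>r^A\big)\leq\exp(-r^{\beta/2})\qquad\text{whenever }|U|\leq\exp(r^\gamma/2).
\]
\end{proposition}

\begin{proof}
Throughout the proof, $r$ is large. Let $s=r^{-\beta}$, so that $T=r^{11/12}$ and $4s^{-1/\alpha}\leq r$. By Propositions~\ref{prop:conc} and~\ref{prop:mean},
\begin{equation}\label{eq:M3}
\|M_s\|\leq3
\end{equation}
outside an event of probability at most $|U|\exp(-r^\beta)$.

\emph{Step 1: A cover.} We use the following theorem of Awerbuch and Peleg \cite{AP90}. Given $h$ balls of radius $\ell$ in a graph and $j\in\NN$, there are sets $W_i$ of radius at most $(2j-1)\ell$ such that each of the balls is contained in some $W_i$ and each vertex lies in at most $2jh^{1/j}$ of the $W_i$.

We apply this to the balls $B_x(\ell)$, $x\in U$, with $j=\lceil r^\gamma\rceil$ and $\ell=\lfloor r/(2j)\rfloor$. Each $W_i$ lies in a ball of radius $r$, and the overlap is at most $m=Cr^\gamma$. We keep only the sets meeting $U$, of which there are at most $m|U|$, and put $U_i=U\cap W_i$. Define
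\[
\psi_i=1\wedge\frac{d(\cdot,X\setminus W_i)}\ell,\qquad\chi_i=\frac{\psi_i}{1\vee\sum_{i'}\psi_{i'}}.
\]
Then $\chi_i$ is supported in $W_i$, $\sum_i\chi_i\leq1$ with equality on $U$, and $|\nabla_e\chi_i|\leq Cm/\ell$.

Call $i$ \emph{bad} if $\kappa(U_i)>r^\eta$, and \emph{good} otherwise. Each $U_i$ shares a touching edge with at most $Cmr^N$ other sets. So, if more than $r^{N+2}$ indices are bad, there are $\lceil r\rceil$ bad indices whose sets share no touching edge. By independence and $H(r)$, this has probability at most
\[
\big(m|U|\exp(-r^\gamma)\big)^{\lceil r\rceil}\leq\euler^{-r}.
\]
Hence, with probability at least $1-\exp(-r^{\beta/2})$, the bound \eqref{eq:M3} holds and at most $r^{N+2}$ indices are bad. We work on this event.

\emph{Step 2: Localization.} Let $f\in\cC(U)$ and $h=f-Pf$. Put $Q(f)=\cE_\omega(f)+s\cE(f)$. By \eqref{eq:M} and \eqref{eq:M3}, $\cE(Pf)\leq3Q(f)$, and so $\cE_\omega(h)\leq8Q(f)$. The product rule and \eqref{eq:P} give
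\[
\sum_i\cE_\omega(\chi_ih)\leq2\cE_\omega(h)+\frac{Cm^3}{\ell^2}\|h\|_2^2\leq CQ(f),
\]
because $m^3T/\ell^2\leq Cr^{5\gamma-13/12}\leq s$.

For good $i$, choose $z_i\in\cN(U_i)\subset\cN(U)$ with $\cE(\chi_ih-z_i)\leq r^\eta\cE_\omega(\chi_ih)$. Then
\[
f-\sum_{i\text{ good}}z_i=Pf+\sum_{i\text{ good}}(\chi_ih-z_i)+\sum_{i\text{ bad}}\chi_ih.
\]
Every edge touches at most $2m$ of the sets $U_i$. So the second term on the right has energy at most $Cmr^\eta Q(f)\leq Cr^{2\eta}Q(f)$. The third term is bounded by $\|h\|_\infty\leq2\|f\|_\infty$ and is supported on at most $Cr^{2N+2}$ vertices. Since $r^\eta s^{1/2}=r^{-\eta/2}$, we arrive at
\begin{equation}\label{eq:loc}
[f]\leq Cr^\eta\cE_\omega(f)^{1/2}+Cr^{-\eta/2}\cE(f)^{1/2}+Cr^{N+1}\|f\|_\infty .
\end{equation}

\emph{Step 3: Absorption.} Given $f$, apply \eqref{eq:loc} to the function $f_1$ from Lemma~\ref{lem:rep} with $k=\lceil r^{q(N+2)}\rceil$. We have $r^{N+1}k^{-\alpha/2}\leq1/r$ and $r^{N+1}\leq k^{1/2}$. Thus
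\[
[f]\leq Ck\,\cE_\omega(f)^{1/2}+C(r^{-\eta/2}+r^{-1})[f].
\]
For large $r$ the last term can be absorbed, and $\kappa(U)\leq Ck^2\leq r^A$.
\end{proof}

\begin{theorem}[Coercivity]\label{thm:H}
There is $\eps_3\in(0,\eps_2(1)]$ such that for $\eps\leq\eps_3$ the statement $H(R)$ holds for all $R\geq1$.
\end{theorem}

\begin{proof}
Choose $R_0>1$ such that for all $R\geq R_0$ the number $r=R^{\eta/A}$ satisfies $r\geq r_1$ and $\sup_xV_x(R)\leq\exp(r^\gamma/2)$. If all edges touching $U$ are open, then $\kappa(U)=1$. So $H(R_0)$ holds for sufficiently small $\eps$.

Assume $H(R')$ for some $R'\geq R_0$, and let $R'<R\leq(R')^{A/\eta}$. Proposition~\ref{prop:step} with $r=R^{\eta/A}$ applies to every $U$ contained in a ball of radius $R$. It gives
\[
\PP(\kappa(U)>R^\eta)\leq\exp(-r^{\beta/2})=\exp(-R^\gamma).
\]
Hence $H((R')^{A/\eta})$ holds, and we iterate.
\end{proof}

\section{Faber-Krahn implies Gaussian bounds}\label{sec:fk}

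This section is deterministic. For a finite set $W$, let $\lambda_\omega(W)$ be the infimum of $\cE_\omega(f)/\|f\|_2^2$ over $0\neq f\in\cC(W)$. Let $v\colon[1,\infty)\to(0,\infty)$ satisfy, for some $N\geq1$ and $C_v$,
\begin{equation}\label{eq:v}
v(t)\leq C_v(t/\tau)^Nv(\tau)\quad\text{and}\quad v(t)\leq C_vt^N,\qquad1\leq\tau\leq t.
\end{equation}
Set $L=2(6D+N+1)$.

\begin{lemma}[Weighted $\ell^2$-bound]\label{lem:fk}
Let $x\in X$, $\vartheta>0$ and $\tau_0\geq1$. Assume that for all $\tau\geq\tau_0$ we have $\lambda_\omega(W)\geq L/\tau$ for every subset $W$ of the cluster of $x$ with $W\subset B_x(2L\sqrt\tau)$ and $|W|\leq\vartheta v(\tau)$. Then
\[
\sum_{y\in X}\euler^{2\xi d(x,y)}p^\omega_t(x,y)^2\leq\frac{C\euler^{4D\xi^2t}}{v(t)},\qquad t\geq\tau_0^L,\quad\xi\in[0,1],
\]
where $C$ depends only on $D$, $N$, $C_v$ and $\vartheta$.
\end{lemma}

\begin{proof}
Write $d=d(x,\cdot)$. For $\tau\geq1$ let
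\[
\psi=(\xi+\tau^{-1/2})d,\qquad f=\euler^\psi p^\omega_\tau(x,\cdot),\qquad Y(\tau)=\|f\|_2^2.
\]
The number of jumps of the walk up to time $\tau$ is dominated by a Poisson variable of mean $D\tau$. Hence all sums below converge, and $Y(1)\leq C$.

For $e=\{y,z\}$ we have
\[
\nabla_e(\euler^{-\psi}f)\,\nabla_e(\euler^\psi f)=(\nabla_ef)^2-2f(y)f(z)(\cosh\nabla_e\psi-1).
\]
Since $\cosh u-1\leq u^2$ for $|u|\leq2$, the heat equation gives
\begin{equation}\label{eq:Y}
Y'\leq-2\cE_\omega(f)-\tau^{-3/2}\langle d\cdot f,f\rangle+4D(\xi^2+\tau^{-1})Y.
\end{equation}

Let $\tau\geq\tau_0$, $\chi=1\wedge(2-d/(L\sqrt\tau))_+$ and $h=\chi f$. Then
\[
\frac L\tau\|f-h\|_2^2\leq\tau^{-3/2}\langle d\cdot f,f\rangle,\qquad\cE_\omega(h)\leq2\cE_\omega(f)+\frac{2D}\tau Y,\qquad\|h\|_1\leq\euler^{2L(1+\xi\sqrt\tau)}.
\]
For $b=\|h\|_1/(\vartheta v(\tau))$, the set $\{h>b\}$ has at most $\vartheta v(\tau)$ elements. Using $h^2\leq(h-b)_+^2+2bh$ and the hypothesis, we get
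\[
\|h\|_2^2\leq\frac\tau L\cE_\omega(h)+\frac{2\|h\|_1^2}{\vartheta v(\tau)}.
\]
We insert these bounds into $Y\leq2\|h\|_2^2+2\|f-h\|_2^2$ and combine the result with \eqref{eq:Y}. For $J(\tau)=\euler^{-4D\xi^2\tau}Y(\tau)$ this yields
\[
J'\leq-\frac{N+1}\tau J+\frac{C\euler^{4L\xi\sqrt\tau-4D\xi^2\tau}}{\tau v(\tau)}\leq-\frac{N+1}\tau J+\frac C{\tau v(\tau)}.
\]
By \eqref{eq:v}, $(\tau^{N+1}J)'\leq Ct^N/v(t)$ on $[\tau_0,t]$. Moreover, \eqref{eq:Y} alone gives $J(\tau_0)\leq C\tau_0^{4D}$. Hence
\[
J(t)\leq\frac C{v(t)}+\frac{C\tau_0^{4D+N+1}}{t^{N+1}}\leq\frac C{v(t)}\qquad\text{for }t\geq\tau_0^L.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
The first inequality in \eqref{eq:green} follows from \eqref{eq:var} and $\cE_\omega\leq\cE$. For the second, let $\delta'=\delta/5$, $\eps_0=\eps_3\wedge\eps_2(\delta')$ and $\theta=\gamma/(48qA)$. For large $K$ set
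\[
r=K^{1/(24qA)},\qquad s=r^{-2A},\qquad\text{so that}\quad T=r^{22qA},\quad K^\theta=r^{\gamma/2}.
\]
By Theorem~\ref{thm:H}, Propositions~\ref{prop:conc}, \ref{prop:mean} and~\ref{prop:step} all apply. They show that
\[
\kappa(U)\leq r^A\qquad\text{and}\qquad\|M_s\|\leq1+\delta'+s
\]
outside an event of probability at most $\exp(-r^{\beta/2})+|U|\euler^{-1/s}\leq\exp(-K^\theta)$.

Let $\mu\in\cC(U\setminus I(U))$ and $f\in\cC(U)$ with $\cE_\omega(f)\leq1$. Subtracting an element of $\cN(U)$ changes neither $\langle\mu,f\rangle$ nor $\cE_\omega(f)$. So we may assume $\cE(f)\leq r^A$. By \eqref{eq:M} and \eqref{eq:P},
\[
\cE(Pf)\leq(1+\delta'+s)(1+r^{-A})\leq1+2\delta',\qquad\|f-Pf\|_2^2\leq Tr^A.
\]
Therefore
\begin{align*}
\langle\mu,f\rangle^2&\leq(1+\delta')\langle\mu,Pf\rangle^2+(1+1/\delta')\langle\mu,f-Pf\rangle^2\\
&\leq(1+\delta)\langle\mu,G_U\mu\rangle+(1+1/\delta')Tr^A\|\mu\|_2^2 .
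\end{align*}
The last coefficient is at most $K$ if $K\geq K_0$. We conclude by \eqref{eq:var}.
\end{proof}

For the remaining proofs we introduce random radii. Fix $\delta\in(0,1]$ and take $\eps$ small depending on $\delta$. Let $R_x$ be the least positive integer such that for all integers $r\geq R_x$,
\begin{equation}\label{eq:R}
\text{\eqref{eq:green} holds for }U=B_x(r),\ K=r,\qquad\text{and}\qquad|B_x(r)\setminus X_\infty|\leq\delta V_x(r).
\end{equation}
We claim that
\begin{equation}\label{eq:Rtail}
\PP(R_x>r)\leq C_\delta\exp(-r^c).
\end{equation}
For the first condition in \eqref{eq:R}, this follows from Theorem~\ref{thm:green} by summation.

For the second, let $k=r^{1/(2N)}$. By Lemma~\ref{lem:islands}, the probability that $B_x(r)$ meets a finite cluster with at least $k$ vertices is at most $Cr^N\exp(-ck^\alpha)$. The events that a given vertex lies in a cluster with fewer than $k$ vertices have probability at most $C\eps\leq\delta/2$. They split into $Ck^N$ families of independent events. Hoeffding's bound for the exponential moments, combined over the families by H\"older's inequality, shows that more than $\delta V_x(r)$ of them occur with probability at most $\exp(-c\delta^2V_x(r)/k^N)$. As $V_x(r)\geq r$, this proves \eqref{eq:Rtail}.

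Given $a\in(0,1)$, let $T_x$ be the least integer, above a large constant depending on $a$, such that
\begin{equation}\label{eq:T}
R_y\leq t^{a/(4L)}\qquad\text{for all }t\geq T_x\text{ and }y\in B_x(3t).
\end{equation}
By \eqref{eq:Rtail}, (V$_N$) and a union bound, $T_x$ has a stretched exponential tail, uniformly in $x$ and $\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Take $\delta=1$, $a=1/2$ and $v(t)=t^{n/2}$. We enlarge $N$ if necessary, so that \eqref{eq:v} holds. Let $x\in X_\infty$, $\tau\geq R_x^2\vee16L^4$, $U=B_x(2L\sqrt\tau)$ and $W\subset U\cap X_\infty$. By \eqref{eq:var} and \eqref{eq:R},
\begin{equation}\label{eq:FK}
\frac1{\lambda_\omega(W)}\leq\sup_{\mu\in\cC(W),\,\|\mu\|_2=1}\langle\mu,G_U^\omega\mu\rangle\leq2\sup_{\mu\in\cC(W),\,\|\mu\|_2=1}\langle\mu,G_U\mu\rangle+\frac\tau{2L}.
\end{equation}
By (S$_n$) and H\"older's inequality, the last supremum is at most $C|W|^{2/n}$. So the hypothesis of Lemma~\ref{lem:fk} holds with a small constant $\vartheta$, and
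\begin{equation}\label{eq:wl2}
\sum_z\euler^{2\xi d(x,z)}p_t^\omega(x,z)^2\leq\frac{C\euler^{4D\xi^2t}}{v(t)},\qquad t\geq(CR_x)^{2L},\quad\xi\in[0,1].
\end{equation}

Let $t\geq T_x$ and let $y$ be in the cluster of $x$ with $d(x,y)\leq t$. By \eqref{eq:T}, the bound \eqref{eq:wl2} holds at both $x$ and $y$ at time $t/2$. The semigroup identity and the Cauchy-Schwarz inequality give
\[
p_t^\omega(x,y)\leq Ct^{-n/2}\exp\big(2D\xi^2t-\xi d(x,y)\big).
\]
Choose $\xi=d(x,y)/(4Dt)$. Transience follows by integrating $p_t^\omega(x,x)$ over $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Condition (S) implies (G) and (V). With the lower volume bound, this gives (S$_n$) and (V$_N$). We take $N$ so large that $v(t)=V_x(\sqrt t)$ satisfies \eqref{eq:v} uniformly in $x$.

On an infinite connected graph, (V) implies that $V_x(\Lambda r)/V_x(r)\to\infty$ as $\Lambda\to\infty$, uniformly in $x$ and $r\geq1$. Applying (S) in $B_x(\Lambda r)$ and using H\"older's inequality, we can therefore absorb the term of order zero:
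\begin{equation}\label{eq:SD}
\|f\|^2_{\frac{2\nu}{\nu-2}}\leq Cr^2V_x(r)^{-2/\nu}\cE(f),\qquad f\in\cC(B_x(r)).
\end{equation}
By H\"older's inequality, the same holds for every larger $\nu$. In particular, for $W\subset U=B_x(r)$,
\begin{equation}\label{eq:GW}
\|\Eins_WG_U\Eins_W\|\leq Cr^2\big(|W|/V_x(r)\big)^{2/\nu}.
\end{equation}
We use \eqref{eq:R} with some $\delta\leq1/2$, to be fixed in (iii). In particular, $X_\infty\neq\emptyset$ almost surely.

(i) By \eqref{eq:FK} and \eqref{eq:GW}, Lemma~\ref{lem:fk} applies. It gives \eqref{eq:wl2} with $v(t)=V_x(\sqrt t)$ and with constants independent of $\delta$. The upper bound follows as before. The factor $V_y(\sqrt t)$ can be replaced by $V_x(\sqrt t)$ because, by (V), their ratio is at most polynomial in $1+d(x,y)/\sqrt t$.

Next, use \eqref{eq:wl2} with $\xi=t^{-1/2}$, the Cauchy-Schwarz inequality and (V). This gives a constant $\Lambda\geq2$ such that
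\begin{equation}\label{eq:mass}
\sum_{z\in B_x(\Lambda\sqrt t/2)}p_t^\omega(x,z)\geq\frac12,\qquad t\geq(CR_x)^{2L}.
\end{equation}
Hence $p_{2t}^\omega(x,x)=\|p_t^\omega(x,\cdot)\|_2^2\geq c/V_x(\sqrt t)$.

(ii) The volume bound is part of \eqref{eq:R}. Let $\nu'=\nu\vee2N$, so that $r\leq Cr^2V_x(r)^{-2/\nu'}$. Let $U=B_x(r)$ and $\mu\in\cC(U\cap X_\infty)$. By \eqref{eq:R}, the dual form of \eqref{eq:SD} and $\|\mu\|_2\leq\|\mu\|_{2\nu'/(\nu'+2)}$,
\[
\langle\mu,G_U^\omega\mu\rangle\leq Cr^2V_x(r)^{-2/\nu'}\|\mu\|^2_{\frac{2\nu'}{\nu'+2}}.
\]
By \eqref{eq:var} and duality, this is the asserted inequality.

(iii) Under (V) and (P), the graph $X$ satisfies the parabolic Harnack inequality and two-sided Gaussian bounds \cite{Del99}. (The counting measure is covered by adding loops.) We use the standard consequence for Dirichlet heat kernels, cf.~\cite{Bar17}. There is $\Lambda'>\Lambda$ such that, for large $t$ and $U=B_x(\Lambda'\sqrt t)$,
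\begin{equation}\label{eq:LLE}
\euler^{-t\Delta_U}(z,z')\geq\frac{c_1}{V_x(\sqrt t)},\qquad z,z'\in B_x(\Lambda\sqrt t).
\end{equation}

Let $x,y\in X_\infty$ with $d(x,y)\leq\sqrt t$, and let $t\geq(C(R_x\vee R_y))^{2L}$. Let $Q$ be multiplication by $\Eins_{U\setminus I(U)}$. By \eqref{eq:GW} and \eqref{eq:R}, we have $\|G_U\|\leq Ct$ and
\[
\|G_U^\omega-QG_UQ\|\leq C\delta t+C\sqrt t,\qquad\|G_U-QG_UQ\|\leq2\|(1-Q)G_U^{1/2}\|\,\|G_U^{1/2}\|\leq C\delta^{1/\nu}t.
\]
Define $\phi(u)=\euler^{-1/u}$ for $u>0$ and $\phi(0)=0$. Then $\phi(G_U/t)=\euler^{-t\Delta_U}$, and on $\cC(U\setminus I(U))$ the operator $\phi(G_U^\omega/t)$ is the Dirichlet heat semigroup of $(X,\omega)$ at time $t$. By polynomial approximation, $\phi$ is uniformly norm continuous on bounded sets of non-negative operators. So, given $\delta_1>0$, for small $\delta$ and large $t$ we have
\[
\|\phi(G_U^\omega/t)-\phi(G_U/t)\|\leq\delta_1 .
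\]

Let $g_x$ and $g_y$ be the restrictions of $p_t^\omega(x,\cdot)$ and $p_t^\omega(y,\cdot)$ to $B_x(\Lambda\sqrt t)$. They are supported in $X_\infty$. By \eqref{eq:mass} each has mass at least $1/2$, and by \eqref{eq:wl2} and (V) their squared $\ell^2$-norms are at most $C/V_x(\sqrt t)$. With \eqref{eq:LLE}, we obtain
\[
p_{3t}^\omega(x,y)\geq\langle g_x,\phi(G_U^\omega/t)g_y\rangle\geq\frac{c_1/4-C\delta_1}{V_x(\sqrt t)}.
\]
The constants $c_1$ and $C$ do not depend on $\delta$. We fix $\delta_1$, then $\delta$, and then $\eps_0$, such that
\begin{equation}\label{eq:near}
p_{3t}^\omega(x,y)\geq\frac c{V_x(\sqrt t)}.
\end{equation}

Finally, let $t\geq T_x$ and $d=d(x,y)\leq t^{1-a}$. Put $k=1\vee\lceil C_2d^2/t\rceil$ with a large constant $C_2$, and $\tau=t/(3k)$, so that $\tau\geq ct^a$. Choose points $x=x_0,\dots,x_k=y$ on a geodesic of $X$ with $d(x_i,x_{i+1})\leq\sqrt\tau/3$. By \eqref{eq:R}, \eqref{eq:T} and (V), the sets $B_{x_i}(\sqrt\tau/3)\cap X_\infty$ have at least $cV_{x_i}(\sqrt\tau)$ elements. By \eqref{eq:T}, the bound \eqref{eq:near} with $\tau$ in place of $t$ applies to any two vertices in consecutive sets. The semigroup identity and (V) now give
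\[
p_t^\omega(x,y)\geq\frac{c^k}{V_x(\sqrt\tau)}\geq\frac c{V_x(\sqrt t)}\,\euler^{-Cd^2/t}.\qedhere
\]
\end{proof}

\end{document}
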